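\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\de{\delta}
\def\si{\sigma}
\def\ep{\varepsilon}
\def\phi{\varphi}
\def\R{\mathbb R}
\def\cyl{\mathcal C}
\def\tw{\mathcal G}
\def\op{\mathcal P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Ric}{Ricci}
\DeclareMathOperator{\Sc}{R}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}
\title[Ricci flow of regions with $\sec>0$ in higher dimensions]{Ricci flow of non-collapsed regions with positive sectional curvature in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimension three, lower bounds on sectional curvature and volume guarantee that Ricci flow smooths a region for a definite time. We show that this is false in every dimension $n\geq5$. There are metrics on $S^n$ with $\sec\geq1$ and volume uniformly bounded from below whose Ricci flows become singular in arbitrarily short time. There is also a complete metric on $\R^n$ with positive sectional curvature and Euclidean volume growth whose Ricci flow becomes singular in finite time. In addition we obtain local singularities from positively curved metrics on $S^4$, and a positively curved cone over $S^7$ all of whose contractible smoothings with positive scalar curvature become singular.
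\end{abstract}
\maketitle

\section{Introduction}

This paper is about the lifespan of solutions to Hamilton's Ricci flow \cite{HaThree},
$$\frac{\partial}{\partial t}g=-2\Ric(g),$$
when the initial metric is non-collapsed and has sectional curvature bounded from below.

M. Simon \cite{SimReg} proved the following for complete three dimensional solutions with bounded curvature. Suppose that at time zero a unit ball has volume at least $v_0$ and $\sec\geq-1$. Then
\begin{equation}\label{smoothing}
|\Riem|\leq N^2/t\qquad\text{for }t\leq 1/N^2
\end{equation}
on the concentric ball of radius $1-\alpha$, where $N=N(v_0,\alpha)$. Hochard \cite{Hoc} and Simon--Topping \cite{ST} extended the theory to lower Ricci bounds in dimension three.

In dimension three, a lower bound on sectional curvature is the same as a lower bound on the curvature operator. So Simon's theorem has two natural versions in higher dimensions. The one for the curvature operator is true. Bamler, Cabezas-Rivas and Wilking \cite{BCW} obtained a uniform existence time and \eqref{smoothing} from a lower volume bound and a lower bound on the curvature operator, or more generally a lower PIC1 bound. See \cite{Lai} for the local PIC1 statement and \cite{SimSur} for a survey. Correspondingly, manifolds with Euclidean volume growth and non-negative curvature operator, or non-negative complex sectional curvature, flow for all time \cite{SS,CW}.

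The version for sectional curvature is the one needed in comparison geometry, and to our knowledge it has been open for all $n\geq4$. The flow can destroy non-negative or positive sectional curvature \cite{Ni,BW,BK}, but this does not limit its lifespan. Under a lower Ricci bound, \eqref{smoothing} fails because of non-flat Ricci flat spaces with Euclidean volume growth, but there are no such spaces with $\sec\geq0$. We show that the version for sectional curvature is false for all $n\geq5$.

\begin{notation}
Let $(M,g)$ be complete with bounded curvature. By {\it the Ricci flow of $g$} we mean the unique maximal complete solution whose curvature is bounded on compact time intervals \cite{HaThree,Shi,CZ}. It is defined on $[0,T(g))$, and its curvature is unbounded if $T(g)<\infty$. Scalar curvature is denoted by $\Sc$. We say that $g$ is {\it asymptotic to the cone} $g_C=dr^2+r^2h$ if, in suitable coordinates outside a compact set, $r^k|\nabla^k(g-g_C)|\to0$ as $r\to\infty$ for $k=0,1,2$.
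\end{notation}

\begin{theorem}\label{main}
Let $n\geq5$.
\begin{itemize}
\item[(a)] There are $v_0>0$ and smooth metrics $g_i$ on $S^n$ such that
$$\sec(g_i)\geq1,\qquad\vol(S^n,g_i)\geq v_0,\qquad T(g_i)\to0.$$
\item[(b)] There is a smooth complete metric $g$ on $\R^n$ with $\sec(g)>0$ and $T(g)<\infty$ which is asymptotic to a cone over a round sphere. In particular $g$ has bounded curvature and Euclidean volume growth.
\end{itemize}
\end{theorem}

\begin{remark}
By the Bishop--Gromov inequality, the unit balls in (a) have a uniform lower volume bound. Stopping the flows just before $T(g_i)$, we see that \eqref{smoothing} fails. So does every other bound for $|\Riem|$ by a continuous function of $t>0$ on a uniform time interval.
\end{remark}

\begin{remark}
We do not know whether Theorem \ref{main} holds for $n=4$.
\end{remark}

We deduce Theorem \ref{main} from the existence of one positively curved region which forces a singularity. Write $n=m+3$, and let $\iota$ be the involution $(-\mathrm{id},\mathrm{id})$ of $S^{n-1}\subset\R^m\times\R^3$.

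\begin{theorem}\label{region}
Let $n\geq5$. There is an $\iota$-invariant metric $dr^2+h(r)$ with $\sec>0$ on some annulus $[r_0,r_1]\times S^{n-1}$ with the following properties.
\begin{itemize}
\item[(i)] $\partial_rh>0$, and $h(r)$ is a multiple of the standard metric for $r$ near $r_0$ and $r_1$.
\item[(ii)] Let $(M^n,g)$ be closed, with $\Sc\geq0$, and suppose that it contains this annulus isometrically as a separating subset. If $\iota$ extends to an isometric involution of $M$, then $T(g)\leq1$.
\end{itemize}
\end{theorem}

A closed three-manifold with $\sec>0$ shrinks to a round point \cite{HaThree}. Our construction also shows that from dimension four on, a positively curved sphere need not shrink to a point.

\begin{theorem}\label{local}
For every $n\geq4$ there is a metric $g$ on $S^n$ with $\sec>0$ whose Ricci flow has bounded curvature, up to time $T(g)$, on some non-empty open set.
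\end{theorem}

The limit space in Theorem \ref{main}(a) is the spherical suspension of a round sphere, and the singularities come from the way it is approximated. In dimension eight, a cone by itself can be the obstruction.

\begin{theorem}\label{cone}
There is a metric $h$ on $S^7$ with $\sec(h)>1$ such that the following hold for $g_C=dr^2+r^2h$.
\begin{itemize}
\item[(a)] Some complete metric on $\R^8$ with $\sec>0$ is asymptotic to $g_C$.
\item[(b)] If $(M^8,g)$ is complete, contractible, asymptotic to $g_C$ and has $\Sc>0$, then $T(g)<\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
Deruelle \cite{Der} showed that the cone over a sphere with curvature operator larger than one is the asymptotic cone of a positively curved expanding gradient soliton on $\R^n$. By Theorem \ref{cone}, $\sec>1$ does not suffice for this.
\end{remark}

\section{Comments on the proof of Theorem \ref{main}, and the role of twisting}

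Consider a manifold which is locally fibred by almost round two-spheres over an almost flat base, and let one fibre have area $4\pi$. To leading order, this fibre disappears at time $1/2$. There are two corrections of second order. If the area of the fibres is a convex function on the base, then diffusion delays the collapse. If the fibration is twisted by a connection, then the curvature of the connection hastens it.

Twisting is also what allows the area to be convex when $\sec>0$. This can be seen in the non-negatively curved metrics on $S^2\times\R^2$ obtained from Cheeger's construction \cite{Che}; see \cite{GT}. Now multiply the metric of the base by $\mu>1$. The delay is divided by $\mu$ and the hastening by $\mu^2$. For these metrics, normalised to have a round central fibre, the delay turns out to be three times the hastening. The net delay is therefore proportional to $3/\mu-1/\mu^2$, which {\it decreases} in $\mu$ at $\mu=1$. Thus enlarging the metric makes the fibre disappear earlier.

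Section \ref{secneck} computes the time of disappearance rigorously. Section \ref{seccross} realises the effect in an increasing family of positively curved metrics on $S^{n-1}$. An increasing family, traversed slowly, gives a positively curved metric $dr^2+h(r)$. We arrange that the time of disappearance, as a function of $r$, has an interior minimum. The cross-section needs two dimensions for the fibre and two for the twisting, and this is why $n\geq5$.

It remains to rule out that the thin fibres are rounded off and the flow continues smoothly. We do this in Section \ref{secpinch} with Bamler's concentration estimate for conjugate heat kernels \cite{Bam}. A kernel based at a much later time cannot be concentrated where the scalar curvature is large. On the other hand, the symmetry $\iota$ and the intermediate value theorem force one such kernel to be concentrated there.

The first neckpinches were constructed by Simon \cite{SimPinch} and Angenent--Knopf \cite{AK}. Song \cite{Son} showed in dimension three that local singularities can arise from metrics with $\Sc>0$ and no stable minimal sphere. Slowly varying cross-sections were used under lower Ricci bounds by Colding--Naber \cite{CN}.

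\section{Some local results}

The first lemma is a standard consequence of Perelman's Pseudolocality Theorem.

\begin{lemma}\label{persist}
Let $(X^n,\hat g(t))_{t\in[0,S]}$ be a complete Ricci flow with bounded curvature and positive injectivity radius. Let $(M^n_i,g_i(t))_{t\in[0,S_i]}$, $S_i\leq S$, be Ricci flows on closed manifolds. Let $\Psi_i$ be embeddings into $M_i$ of open sets exhausting $X$, with $\Psi_i^*g_i(0)\to\hat g(0)$ in $C^\infty_{loc}$. Then $\Psi_i^*g_i(t)-\hat g(t)\to0$ in $C^\infty_{loc}$, uniformly in $t\in[0,S_i]$.
\end{lemma}

\begin{proof}
Theorem 10.3 of \cite{Per} gives $\ep(n)>0$ with the following property. If a ball $B_r(x)$ in a closed solution initially has $|\Riem|\leq r^{-2}$ and at least $1-\ep$ times the Euclidean volume, then $|\Riem|(x,t)\leq(\ep r)^{-2}$ for as long as the solution exists and $t\leq(\ep r)^2$.

For one fixed $r>0$, these hypotheses hold strictly at all points and times of $\hat g$. So on each compact subset of $X$, for large $i$, the curvature of $\Psi_i^*g_i(t)$ is at most $(\ep r)^{-2}$ for $t\leq\min(S_i,(\ep r)^2)$. By Shi's local estimates, in the form which uses initial derivative bounds, every subsequence has a smoothly convergent subsequence. The limit is a complete flow with bounded curvature and initial value $\hat g(0)$. It equals $\hat g$ by \cite{CZ}. Finitely many repetitions prove the lemma.
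\end{proof}

For a Ricci flow on a closed manifold and $t_1\le t_2$, let $\nu_{q,t_2;t_1}$ be the conjugate heat kernel measure at time $t_1$ based at $(q,t_2)$. It is a probability measure, and for smooth $f$
\begin{equation}\label{duality}
\frac d{dt}\int f\,d\nu_{q,t_2;t}=\int(\partial_t-\Delta)f\,d\nu_{q,t_2;t}.
\end{equation}

\begin{lemma}\label{kernel}
Let $t_1<t_2$, $\nu=\nu_{q,t_2;t_1}$, $d=d_{g(t_1)}$ and $H_n=\frac{(n-1)\pi^2}2+4$.
\begin{itemize}
\item[(a)] $\int\Sc(\cdot,t_1)\,d\nu\leq\frac n{2(t_2-t_1)}$.
\item[(b)] There is a point $c$, called a centre of $\nu$, with $\int d^2(c,\cdot)\,d\nu\leq H_n(t_2-t_1)$.
\item[(c)] If $\iota$ is an isometry of the flow fixing $q$, then $d(c,\iota c)\leq2\sqrt{H_n(t_2-t_1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{duality}, $I(t)=\int\Sc\,d\nu_{q,t_2;t}$ satisfies $I'=2\int|\Ric|^2d\nu_{q,t_2;t}\geq\frac2nI^2$. It is finite on $[t_1,t_2]$, which gives (a). Part (b) is the existence of $H_n$-centres, proved in Section 3 of \cite{Bam}. In (c), $\nu$ is $\iota$-invariant, so $\iota c$ is also a centre. Now integrate the triangle inequality.
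\end{proof}

The next two lemmas build positively curved manifolds from their cross-sections.

\begin{lemma}\label{slow}
Let $h_\si$, $\si\in[-1,5]$, be a smooth family of metrics on $S^{n-1}$ with $\sec(h_\si)>0$ and $\partial_\si h_\si>0$. There is $\beta>0$ such that for every $r_0\geq1$ the metric
$$dr^2+h_{\si(r)},\qquad\si(r)=-1+\beta\log(r/r_0),\qquad r_0\leq r\leq r_1:=r_0e^{6/\beta},$$
has $\sec>0$.
\end{lemma}

\begin{proof}
We have $\si'=\beta/r$ and $\si''=-\beta/r^2$. The second fundamental form of a cross-section is $\mathrm{II}=\frac12\si'\partial_\si h$. Let $X,Y$ be orthonormal and tangent to it. With $c,C>0$ depending only on the family, the Gauss, Codazzi and Riccati equations give
\begin{gather*}
\Riem(X,Y,X,Y)\geq c-C\beta^2,\qquad|\Riem(X,Y,X,\partial_r)|\leq C\beta/r,\\
\Riem(X,\partial_r,X,\partial_r)=-\tfrac12\partial_r^2h(X,X)+|\mathrm{II}(X,\cdot)|^2\geq(c\beta-C\beta^2)/r^2.
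\end{gather*}
Every plane has an orthonormal basis $X$, $a_1Y+a_2\partial_r$. Its curvature is at least
$$(c-C\beta^2)a_1^2-2C\beta|a_1|\,|a_2/r|+(c\beta-C\beta^2)(a_2/r)^2.$$
This is positive when $\beta$ is small.
\end{proof}

\begin{lemma}\label{ends}
Let $dr^2+h(r)$ have $\sec>0$ and $\partial_rh>0$ on $[r_0,r_1]\times S^{n-1}$. Suppose that $h(r)$ is a multiple of the standard metric near $r_0$, and a multiple of a fixed metric $h_\infty$ near $r_1$. Let $\lambda>0$ be sufficiently small.
\begin{itemize}
\item[(a)] The metric extends to a complete metric $g$ on $\R^n$ with $\sec>0$ which is asymptotic to the cone over $\lambda^2h_\infty$.
\item[(b)] If $h_\infty$ is the standard metric, then for large $L$ the metric also extends to a metric $g_L$ on $S^n$ with $\sec\geq L^{-2}$ and volume at least $v_0L^n$, where $v_0>0$ is independent of $L$. As $L\to\infty$, every sequence $(S^n,g_L,p_L)$ subconverges smoothly to $(\R^n,g)$ or to flat $\R^n$.
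\end{itemize}
The pieces which are added are warped products.
\end{lemma}

\begin{proof}
Near each end the metric has the form $dr^2+j(r)^2\bar h$ with $j'>0$. So we can write $(j')^2=\Theta(j^2)$. With $u=j^2$, the radial and tangential sectional curvatures are $-\Theta'(u)$ and $(\sec(\bar h)-\Theta(u))/u$. All others are convex combinations of these.

At the inner end, extend $\Theta$ smoothly to $u=0$ with $\Theta'<0$ and $\Theta(0)=1$. Then $j$ is odd about its zero and has slope one there, so the metric closes up smoothly. At the outer end, where $u=u_1$ say, extend $\Theta$ with $\Theta'<0$ and $\Theta=\lambda^2+1/u$ for large $u$. This proves (a).

For (b), replace the outer $\Theta$ by $\Theta_L=\Theta-\chi(u)u/L^2$, where $\chi$ is non-decreasing, vanishes near $u_1$, and equals $1$ for $u\geq u_1+1$. Then $\sec\geq L^{-2}$ where $u\geq u_1+1$. For large $L$ this also holds on the remaining compact part. The function $\Theta_L$ has a simple zero $u_L\in[\lambda^2L^2,L^2]$. The solution of $j''=j\Theta_L'(j^2)$ is even about the point where $j^2=u_L$, and we double the manifold there. Since $|j'|\leq1$, the volume is at least $c(n)\int_{\sqrt{u_1}}^{\lambda L}j^{n-1}dj$.

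If the points $p_L$ stay at bounded distance from one of the two poles, the limit is $(\R^n,g)$. If their distance from the poles tends to infinity, then $j(p_L)\to\infty$, while $j''$ and its derivatives tend to zero. In that case the limit is flat $\R^n$.
\end{proof}

\section{The lifespan of a twisted neck}\label{secneck}

Let $m\geq2$ and $\cyl=S^2\times\R^m\times\R$, with points $(\omega,x,z)$. Put $y=(x,z)$, $\cyl(a)=\{|y|<a\}$ and $\iota(\omega,x,z)=(\omega,-x,z)$. Write
$$g_S=d\rho^2+\sin^2\!\rho\,d\theta^2,\qquad K=\partial_\theta,\qquad A=\tfrac12(x_1dx_2-x_2dx_1).$$
For $\tau>0$, $F\in\R$ and small $\de>0$, the round and the twisted cylinder are
\begin{align*}
\bar g_\tau&=dx^2+dz^2+2\tau g_S,\\
\tw_\tau&=dx^2+dz^2+2\tau\big(d\rho^2+\sin^2\!\rho\,(d\theta+\de FA)^2\big).
\end{align*}
The first is a Ricci flow when $\partial_t=-\partial_\tau$, and it has $\Sc=1/\tau$. For a symmetric two-tensor $k$ on $\cyl$ let
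$$\langle k\rangle(y)=\frac1{8\pi}\int_{S^2}\tr_{g_S}(k|_{TS^2})\,d\!\vol_{g_S},$$
so that $\langle g_S\rangle=1$. We call $k$ {\it quadratic} if it is $\iota$-invariant, independent of $z$, and a polynomial of degree at most two in $x$ with coefficients which are smooth on $S^2$. In that case $\langle k\rangle$ is a constant plus a quadratic form in $x$.

Let $(M,g)$ have an isometric involution $\iota$. We say that $p\in M$ is the centre of an {\it $\eta$-neck of scale $\tau$} if there is an $\iota$-equivariant embedding $\Psi:\cyl(1/\eta)\to M$ such that $p\in\Psi(S^2\times\{0\})$ and $\tau^{-1}\Psi^*g$ is $\eta$-close to $\bar g_1$ in $C^{\lfloor1/\eta\rfloor}$. Throughout,
$$w=\de^{-1/100}.$$

\begin{theorem}\label{neck}
There is $l=l(n)$ with the following property. Let $F$ and the quadratic tensor $k_0$ range over a set on which $F$, and the coefficients of $k_0$ in each $C^j$ norm, are bounded. Put
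\begin{equation}\label{shift}
u_0=\langle k_0\rangle,\qquad b=\frac{u_0(0)}2+\frac{\Delta u_0}4-\frac{F^2}{36},\qquad T_*=\frac12+b\de^2.
\end{equation}
Let $\eta>0$, and let $\de$ be sufficiently small, depending on $\eta$ and this set.

Suppose that $(M^n,g(t))_{t\in[0,1]}$ is a Ricci flow on a closed manifold with an isometric involution $\iota$. Suppose that $\Psi:\cyl(w)\to M$ is an equivariant embedding with
\begin{equation}\label{initial}
\|\Psi^*g(0)-\tw_{1/2}-\de^2k_0\|_{C^l}\leq\de^{2.9}.
\end{equation}
Then for every $\tau_*\in[\de^{5/2},1/10]$, each $p\in\Psi(S^2\times\{0\})$ is the centre of an $\eta$-neck of scale $\tau_*$ at time $T_*-\tau_*$.
\end{theorem}

\begin{proof}
Set $\tau=T_*-t$ and $\bar g=\bar g_\tau$. The connection $\nabla$ of $\bar g$ does not depend on time. Norms are taken with respect to $\bar g$, and in $C^j$ norms we use the scale invariant derivative $\sqrt\tau\,\nabla$. The Ricci--DeTurck operator is
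$$\op(g)=\partial_tg+2\Ric(g)-\mathcal L_{W(g)}g,\qquad W(g)^c=g^{ab}\big(\Gamma(g)-\Gamma(\bar g)\big)^c_{ab}.$$
It has the form
\begin{equation}\label{deturck}
\op(g)=\partial_tg-g^{ab}\nabla_a\nabla_bg+g^{-1}*g*\Riem(\bar g)+g^{-1}*g^{-1}*\nabla g*\nabla g
\end{equation}
(see \cite{Shi}). Its linearisation at $\bar g$ is $\partial_t-\Delta_L$, where $\Delta_L$ is the Lichnerowicz Laplacian.

\smallskip\noindent{\bf Step 1. The error of the twisted cylinder.}
The metric $\tw=\tw_\tau$ is a connection metric with totally geodesic fibres and parallel curvature form $\de F\,dx_1\wedge dx_2$. O'Neill's formulae give
$$\partial_t\tw+2\Ric(\tw)=\de^2F^2\big(K^\flat\otimes K^\flat-|K|^2(dx_1^2+dx_2^2)\big),$$
with $K^\flat=\tw(K,\cdot)$. The Laplacian of $\tw$ is $\sum_i(\partial_i-\de FA_iK)^2+\partial_z^2+\frac1{2\tau}\Delta_S$, and $\sum_i\partial_iA_i=0$. Since $-W(\tw)$ is the tension field of the identity map from $\tw$ to $\bar g$, it follows that
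$$W(\tw)=\de^2Y,\qquad Y=-F^2|A|^2\nabla_KK.$$
On $\cyl(2w\sqrt\tau)$ we have $\tw-\bar g=O(\de w)$ in every $C^j$. Hence on this set
\begin{equation}\label{errorG}
\begin{split}
\op(\tw)&=\de^2E+O(\de^3w^3/\tau),\\
E&=F^2\big(4\tau^2\sin^4\!\rho\,d\theta^2-2\tau\sin^2\!\rho\,(dx_1^2+dx_2^2)\big)-\mathcal L_Y\bar g.
\end{split}
\end{equation}
The tensor $E$ is quadratic. We have $\langle\sin^4\!\rho\,d\theta^2\rangle=\frac13$. Since $Y$ is vertical, the divergence theorem gives $\langle\mathcal L_Y\bar g\rangle=0$. So $\langle E\rangle=\frac43F^2\tau^2$.

\smallskip\noindent{\bf Step 2. An approximate solution.}
We solve $(\partial_t-\Delta_L)k=-E$ in the form $k=ug_S+k'$ with $\langle k'\rangle=0$. Split tensors into blocks with $v=0,1,2$ slots tangent to $S^2$. On each block $\Delta_L=\frac1{2\tau}\Delta_L^S+\Delta_y$, where $\Delta_L^S$ is the Lichnerowicz Laplacian of the unit sphere on $v$-tensors. So the equations for $u$ and $k'$ decouple.

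The equation for $u$ is $\partial_tu=\Delta u-\frac43F^2\tau^2$. We take the solution
$$u=u_0(x)-u_0(0)-\tau\Delta u_0+\tfrac49F^2\tau^3.$$
It satisfies $u=O(|x|^2+\tau)$. By the definition of $b$, it also satisfies $u=u_0-2b+O(\de^2)$ at $t=0$.

For $k'$ we take the quadratic solution with initial value $k_0-u_0g_S$. Let $E'=E-\langle E\rangle g_S$. On the block with $v$ vertical slots, $\tilde k=\tau^{-v/2}k'$ satisfies
$$\partial_t\tilde k=\tfrac1{2\tau}(\Delta_L^S+v)\tilde k+\Delta_x\tilde k-\tau^{-v/2}E'.$$
By \eqref{errorG}, the coefficients of the polynomial $\tau^{-v/2}E'$ are bounded in each $C^j(S^2,g_S)$, uniformly in $\tau$.

The self-adjoint operator $\Delta^S_L+v$ is non-positive on the tensors in question. Indeed, $\Delta_L^S\leq0$ on functions, and $\Delta^S_L\leq-2$ on one-forms and on tensors $fg_S$ with $\int f=0$. On trace-free symmetric tensors $\Delta_L^S=-\nabla^*\nabla-4$. We solve for the coefficients of $\tilde k$ in order of decreasing degree in $x$. Duhamel's formula shows that they are bounded in every Sobolev norm on $S^2$, uniformly for $\tau\in(0,T_*]$.

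It follows that $k=O(w^2)$ in every $C^j$ on $\cyl(2w\sqrt\tau)$. Put $G=\tw+\de^2k$. This is independent of $z$. On $\cyl(2w\sqrt\tau)$, \eqref{deturck} and \eqref{errorG} give
\begin{equation}\label{approx}
\|G-\bar g\|_{C^j}\leq C_j\de w,\qquad\tau|\op(G)|\leq C\de^3w^3\leq\de^{2.9}.
\end{equation}
At $t=0$ we have $\tw_{T_*}=\tw_{1/2}+2b\de^2g_S+O(\de^3w)$, so $G=\tw_{1/2}+\de^2k_0+O(\de^3w)$. Thus $|\Psi^*g(0)-G|\leq2\de^{2.9}$.

\smallskip\noindent{\bf Step 3. The solution follows the approximate solution.}
Let $N=\lceil\log_2(T_*/\tau_*)\rceil\geq2$ and $\kappa=(\tau_*/T_*)^{1/N}$. Then $\frac12\leq\kappa\leq2^{-1/2}$. Put
$$\tau_j=\kappa^jT_*,\qquad e_j=C_0(j+1)\kappa^{-1.1j}\de^{2.9}\qquad(0\leq j\leq N).$$
Since $\kappa^{-1.1N}\leq\de^{-2.75}$, we have $e_j\leq\de^{1/10}$ for small $\de$. We will choose, in this order and depending only on $n$, a small $\ep_0$, then $\ep_1$ and $l$, and then $C_0\geq2$. We prove the following statement by induction.

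\begin{itemize}
\item[$(I_j)$] There is an equivariant embedding $\Psi_j:\cyl(w\sqrt{\tau_j})\to M$ with $p\in\Psi_j(S^2\times\{0\})$ such that, at $\tau=\tau_j$,
$$\|\Psi_j^*g-\bar g\|_{C^l}\leq\ep_1,\qquad|\Psi_j^*g-G|\leq e_j.$$
\end{itemize}

Step 2 gives $(I_0)$. Assume $(I_j)$ with $j<N$. Rescale the metrics, time and $y$ parabolically, and shift time, so that $\tau_j=1$ and $\tau=1-t$. We work on the interval $0\leq t\leq1-\kappa$, whose length lies between $1/4$ and $1/2$.

If $\ep_1$ is small and $l,w$ are large, then $\Psi_j^*g(t)$ is $\ep_0$-close to $\bar g$ in $C^{20}$ on $\cyl(0.99w)$ throughout this interval. Otherwise a sequence of counterexamples, translated in $y$, would contradict Lemma \ref{persist}.

Let $\chi(|y|)$ be a cut-off function with uniformly bounded derivatives which equals one on $\cyl(0.97w)$ and is supported in $\cyl(0.99w)$. Put $\tilde g=\chi\Psi_j^*g+(1-\chi)\bar g$ on $\cyl$. Consider the harmonic map heat flow $\Phi_t:(\cyl,\tilde g)\to(\cyl,\bar g)$ with $\Phi_0=\mathrm{id}$. When $\tilde g=\bar g$, the solution is the identity. The cylinder has bounded geometry, so the implicit function theorem in parabolic H\"older spaces gives a unique solution near the identity on the whole interval. It is $C\ep_0$-close to the identity in $C^5$. So the $\Phi_t$ are diffeomorphisms, and by uniqueness they commute with $\iota$.

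The metrics $\hat g=(\Phi_t)_*\tilde g$ are $C\ep_0$-close to $\bar g$ in $C^4$, and $\op(\hat g)=0$ on $\cyl(0.96w)$. Let $D=\hat g-G$. By \eqref{deturck} and \eqref{approx},
\begin{align*}
(\partial_t-\hat g^{ab}\nabla_a\nabla_b)|D|^2\leq{}&-|\nabla D|^2+4\Riem(\bar g)_{acbd}D^{ab}D^{cd}\\
&+C\ep_0|D|(|D|+|\nabla D|)+C\de^{2.9}|D|.
\end{align*}
Here the Ricci terms of $\Delta_L$ have cancelled against the time derivative of the norm. If $D^v$ is the vertical block of $D$, the curvature term equals
$$\tfrac2\tau\big((\tr D^v)^2-|D^v|^2\big)\leq\tfrac2\tau|D|^2.$$
For small $\ep_0$ we conclude that
$$(\partial_t-\hat g^{ab}\nabla_a\nabla_b)(\tau^{2.2}|D|^2)\leq C\de^{5.8}.$$
Also $|D|\leq1$. The maximum principle on $\cyl(0.95w)$ gives
$$\tau^{2.2}|D|^2\leq e_j^2+C\de^{5.8}t+\exp\big(\sqrt{1+|y|^2}-0.95w+Ct\big).$$
On $\cyl(0.9w)$ the last term is at most $Ce^{-w/20}\leq\de^{5.8}$. So on this set, at $\tau=\kappa$,
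$$|D|\leq\kappa^{-1.1}(e_j+C\de^{2.9})\leq e_{j+1},$$
provided that $C_0\geq C$.

Interior Schauder estimates for $\op(\hat g)=0$ bound each derivative of $\hat g$ on $\cyl(0.9w)$ at $\tau=\kappa$, independently of $j$ and $\de$. Moreover $|\hat g-\bar g|\leq2\de^{1/10}$ there. By interpolation,
\begin{equation}\label{allder}
\hat g-\bar g\to0\quad\text{in every $C^i(\cyl(0.89w))$ at $\tau=\kappa$, as $\de\to0$,}
\end{equation}
uniformly in $j$.

The point $\Phi_{1-\kappa}(\Psi_j^{-1}(p))$ is fixed by $\iota$. So it has $x=0$, and it has $|z|\leq1$. Define $\Psi_{j+1}$ to be $\Psi_j\circ\Phi_{1-\kappa}^{-1}$, preceded by the translation in $z$ which takes $S^2\times\{0\}$ to the sphere through this point. This translation preserves $G$, $\bar g$ and $\iota$. Since $\sqrt\kappa<0.85$, we obtain $(I_{j+1})$.

Finally, \eqref{allder} in the last step gives the required neck at $\tau_N=\tau_*$.
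\end{proof}

\section{Positively curved cross-sections}\label{seccross}

\begin{theorem}\label{cross}
Let $m\geq2$. There is a smooth family $(F(\si),k_0(\si))$, $\si\in[1,3]$, of numbers and quadratic tensors such that the function $b$ of \eqref{shift} satisfies
$$b(2)<\min\big(b(1),b(3)\big),$$
and such that the following holds. For each small $\de$ there is a smooth family $h_\si$, $\si\in[-1,5]$, of $\iota$-invariant metrics on $S^{m+2}$ with these properties.
\begin{itemize}
\item[(i)] $\sec(h_\si)>0$ and $\partial_\si h_\si>0$.
\item[(ii)] $h_\si$ is a multiple of the standard metric for $\si\notin(0,4)$.
\item[(iii)] For $\si\in[1,3]$ there are equivariant coordinates $(\omega,x)$ around the fixed sphere of $\iota$ in which, for every $l$,
$$\|h_\si+dz^2-\tw_{1/2}-\de^2k_0(\si)\|_{C^l(\cyl(w))}\leq C_l\de^3w^3.$$
Here $\tw$ is formed with $F(\si)$, and $C_l$ is independent of $\de$ and $\si$.
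\end{itemize}
\end{theorem}

\begin{proof}
{\bf Step 1. A thin doubly warped sphere.}
Consider metrics
$$g_0=ds^2+\psi(s)^2g_{S^{m-1}}+f(s)^2g_S,\qquad0\leq s\leq s_0,$$
where $\psi,f>0$ except that $\psi(0)=f(s_0)=0$. Such a metric is smooth on $S^{m+2}$ if $\psi$ is odd about $0$ with slope $1$ and even about $s_0$, while $f$ is even about $0$ and odd about $s_0$ with slope $-1$. Its curvature operator is diagonal in an adapted frame, with entries
\begin{equation}\label{eigen}
-\frac{\psi''}\psi,\quad-\frac{f''}f,\quad-\frac{\psi'f'}{\psi f},\quad\frac{1-(\psi')^2}{\psi^2},\quad\frac{1-(f')^2}{f^2}.
\end{equation}
If the first two are positive on $[0,s_0]$, then so are all five. These conditions are convex in $(\psi,f)$. After scaling to $s_0=\pi/2$, such a metric is therefore joined to the standard one through metrics of the same kind.

Choose a smooth, positive, non-increasing function $e$ with $e(0)=1$ and $e=\de^2$ on $[\frac12,\infty)$. Let $\Theta(u)=(1-u)e(u)$, and let $f$ solve $f''=f\Theta'(f^2)$ with $f(0)=1$, $f'(0)=0$. Then $(f')^2=\Theta(f^2)$, and $f=\cos\de s$ for $\de s\leq\pi/4$. At its first zero $s_0$ the function $f$ is odd with slope $-1$. On $[0,1]$ we have $-\Theta'\geq e\geq\Theta$ and $\Theta\leq1-u$. So $-f''/f>0$ and
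\begin{equation}\label{fbounds}
-f''/f\geq(f')^2,\qquad(1-(f')^2)/f^2\geq1.
\end{equation}
Choose $\psi$ even about $s_0$, with $-\psi''/\psi>0$ and $\psi=\de^{-1}\sin\de s$ for $\de s\leq\frac12$. Then all entries of \eqref{eigen} are positive, and they are at least $\de^2$ where $\de s\leq\frac12$.

We use $\hat x=s\xi\in\R^m$, $\xi\in S^{m-1}$, as a coordinate, and we put $J=\hat x_1\partial_{\hat x_2}-\hat x_2\partial_{\hat x_1}$.

\smallskip\noindent{\bf Step 2. Twisting.}
We first lengthen the orbits of $K$, so that the fibre over $s=0$ will be round after the twisting. For $0\leq\ep\leq\frac14$ define a smooth metric by
$$g_\ep^{-1}=g_0^{-1}-\ep^2K\otimes K.$$
Let $\phi=f\sin\rho\leq1$. Where $\phi>0$ we have $g_0=\check g+\phi^2d\theta^2$ and $g_\ep=\check g+\tilde\phi^2d\theta^2$, with $\tilde\phi=\phi(1-\ep^2\phi^2)^{-1/2}$. The curvature operator of $g_\ep$ consists of two blocks: that of $\check g$, and
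$$-\frac{\Hess\tilde\phi}{\tilde\phi}=\frac1{1-\ep^2\phi^2}\Big(-\frac{\Hess\phi}\phi-\frac{3\ep^2}{1-\ep^2\phi^2}\,d\phi^2\Big).$$
By the Cauchy--Schwarz inequality and \eqref{fbounds},
$$d\phi^2\leq(f')^2ds^2+f^2d\rho^2\leq-\Hess\phi/\phi.$$
Moreover $3\ep^2/(1-\ep^2\phi^2)\leq\frac15$. So the least eigenvalue of the curvature operator of $g_\ep$ is at least $\frac45$ times that of $g_0$. By continuity this holds everywhere.

We now apply Cheeger's construction \cite{Che} to $g_{1/4}$ and the Killing field
$$X=\tfrac14K-12m\de J.$$
The map $\pi(p,\zeta)=\exp(-\zeta X)(p)$ is a Riemannian submersion from $(S^{m+2}\times\R,\,g_{1/4}+d\zeta^2)$ onto $(S^{m+2},h)$, where
$$h^{-1}=g_{1/4}^{-1}+X\otimes X.$$
Horizontal planes project injectively to $TS^{m+2}$, so O'Neill's formula gives $\sec(h)>0$. Replacing $X$ by $aX$, $0\leq a\leq1$, joins $h$ to $g_{1/4}$ through positively curved metrics. Since $|X|\leq C(m)$ where $\de s\leq\frac12$, the horizontal planes over this set have curvature at least $c(m)\de^2$ in $S^{m+2}\times\R$.

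On the same set, define a metric $\gamma$ in the $\hat x$ variables by
$$\gamma^{-1}=(ds^2+\psi^2g_{S^{m-1}})^{-1}+(12m\de)^2J\otimes J,$$
and let $J^\flat=\gamma(J,\cdot)$. Then $h^{-1}=\gamma^{-1}-3m\de(J\otimes K+K\otimes J)+f^{-2}g_S^{-1}$. Inverting this gives
\begin{equation}\label{hformula}
h=\gamma+f^2d\rho^2+\frac{\phi^2}{1-9m^2\de^2|J|_\gamma^2\phi^2}\,(d\theta+3m\de J^\flat)^2.
\end{equation}

\smallskip\noindent{\bf Step 3. Enlarging the base.}
Fix a cut-off function $\chi\geq0$ which equals one on $[0,\frac14]$ and is supported in $[0,\frac12)$. Put
$$h^\mu=h+(\mu-1)\chi(\de s)\gamma.$$
We claim that $\sec(h^\mu)>0$ for $1\leq\mu\leq\mu_0$, where $\mu_0>1$ {\it does not depend on $\de$}.

Add $(\mu-1)\pi^*(\chi\gamma)$ to the metric of $S^{m+2}\times\R$. This does not change the horizontal spaces, and $\pi$ becomes a Riemannian submersion onto $h^\mu$. Over $\{\de s\leq\frac12\}$ use the variables $\bar y=(\de\hat x,\de\zeta)$. The new metric has the form
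$$\de^{-2}\beta_\mu+g_{\bar y},\qquad g_{\bar y}=f^2d\rho^2+\tilde\phi^2d\theta^2,$$
with no cross terms. Here $\beta_\mu$ is a metric in the $\bar y$ variables which depends smoothly on $\mu$. Neither $\beta_\mu$ nor the fibre metrics $g_{\bar y}$ depend on $\de$ or $\zeta$.

The curvature tensor of such a metric, with all indices lowered, has three parts. The first is the intrinsic curvature of the fibres. The second is the Codazzi term, with three vertical indices, which is determined by $g_{\bar y}$ and $\partial_{\bar y}g_{\bar y}$. These two do not depend on $\mu$. Each remaining term contains two $\bar y$-derivatives in total, so that it and its $\mu$-derivative have norm $O(\de^2)$. Hence the curvature tensor changes by at most $C(m)(\mu-1)\de^2$. By Step 2, horizontal planes keep positive curvature if $\mu-1$ is small, depending only on $m$. O'Neill's formula proves the claim.

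\smallskip\noindent{\bf Step 4. The family.}
Let $Q$ be a constant and put $x=\sqrt\mu\,\hat x$. We have $J^\flat=2A/\mu+O(\de^2|x|^3)$ and $f^2=1-\de^2|x|^2/\mu+O(\de^4|x|^4)$. Taylor expansion of \eqref{hformula} shows that $(1+\de^2Q)h^\mu$ satisfies the estimate in (iii), with $F=6m/\mu$ and
$$k_0=Q(g_S+dx^2)+\frac1\mu\Big(9m^2(x_1^2+x_2^2)\sin^4\!\rho\,d\theta^2-|x|^2g_S\Big)+q_{ij}(x)dx^idx^j.$$
The $q_{ij}$ are quadratic forms coming from the expansion of $\mu\gamma$. They do not depend on $\de$. It follows that $u_0=Q+\mu^{-1}\big(3m^2(x_1^2+x_2^2)-|x|^2\big)$, and \eqref{shift} becomes
$$b=\frac Q2+B(\mu),\qquad B(\mu)=\frac{3m^2-m/2}\mu-\frac{m^2}{\mu^2}.$$
Since $3m^2-m/2>2m^2$, the function $B$ is strictly decreasing for $\mu\geq1$.

Let $\mu(\si)$ be smooth and non-decreasing, with $\mu=1$ for $\si\leq1$ and $\mu=\mu_0$ for $\si\geq2$. Let $Q(\si)=(B(1)-B(\mu_0))\si$. For $\si$ near $[1,3]$ put
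$$h_\si=(1+\de^2Q(\si))\,h^{\mu(\si)}.$$
Then (i) holds for these $\si$, and $b(1)-b(2)=b(3)-b(2)=\frac12(B(1)-B(\mu_0))>0$.

Steps 1--3 join both ends of this family to the standard metric through $\iota$-invariant metrics with $\sec>0$. So we can extend it smoothly to $[-1,5]$ with $\sec>0$ and (ii). Finally, multiply by a positive non-decreasing function of $\si$ which equals one on $[1,3]$ and has large logarithmic derivative outside a small neighbourhood of $[1,3]$. This achieves $\partial_\si h_\si>0$ everywhere.
\end{proof}

\section{Proof of Theorem \ref{region}}\label{secpinch}

\begin{proof}
Apply Lemma \ref{slow} to the family of Theorem \ref{cross}. This gives a positively curved annulus satisfying (i). As $r_0\to\infty$, its metric converges to $h_\si+dz^2$ within distance $w$ of the cross-section with parameter $\si$, smoothly and uniformly in $\si\in[1,3]$. For each small $\de$ we fix $r_0$ so large that \eqref{initial} holds for all these $\si$.

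We show that (ii) holds when $\de$ is small. Suppose instead that the flow of $(M,g)$ exists on $[0,1]$ along a sequence $\de\to0$. All limits below refer to this sequence. The flow preserves the isometry $\iota$ and the condition $\Sc\geq0$.

Let $Z_\si$ be the fixed two-sphere of $\iota$ in the cross-section with parameter $\si$. Let $\si_*\in(1,3)$ be a point where $b$ attains its minimum, and put
$$Z^-=\bigcup_{1\leq\si\leq\si_*}Z_\si,\qquad Z^+=\bigcup_{\si_*\leq\si\leq3}Z_\si.$$
Consider the times
$$t_1=\tfrac12+b(\si_*)\de^2-\de^{5/2},\qquad t_2=t_1+2n\de^{5/2}<1.$$
Rescale the flow by $\de^{-5/2}$, so that $t_2-t_1=2n$. From now on, distances, balls and $\Sc$ refer to time $t_1$. By Theorem \ref{neck}, every point of $Z_\si$, $1\leq\si\leq3$, is the centre of an $o(1)$-neck of scale
$$\tau(\si)=1+\de^{-1/2}\big(b(\si)-b(\si_*)\big)\geq1.$$
We have $\tau(\si_*)=1$, while $\tau(1),\tau(3)\to\infty$.

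Write $\nu_q=\nu_{q,t_2;t_1}$ and $H=\sqrt{2nH_n}$, and choose a centre $c(q)$ of each $\nu_q$. Lemma \ref{kernel} gives
\begin{equation}\label{facts}
\int\Sc\,d\nu_q\leq\tfrac14,\qquad\int d(c(q),\cdot)\,d\nu_q\leq H,\qquad\nu_q\big(B_{2H}(c(q))\big)\geq\tfrac34.
\end{equation}
It also gives
\begin{equation}\label{symm}
d(c(q),\iota c(q))\leq2H\qquad\text{if }\iota q=q.
\end{equation}

\smallskip\noindent{\bf Step 1.} {\it $d(Z_1,Z^+)\to\infty$ and $d(Z_3,Z^-)\to\infty$.}

A fixed point of $\iota$ at bounded distance from $p\in Z_1$ lies in the neck around $p$. It is therefore joined to $p$ by a curve of fixed points along which $\Sc\to0$. This curve misses $Z_{\si_*}$, where $\Sc\to1$. But every curve of fixed points from $Z_1$ to $Z^+$ meets $Z_{\si_*}$, because the cross-sections separate $M$. The argument for $Z_3$ is the same.

\smallskip\noindent{\bf Step 2.} {\it There is $C_1=C_1(n)$ such that, if $q$ or $c(q)$ stays at bounded distance from $Z_1\cup Z_3$, then $d(q,c(q))\leq C_1$ for small $\de$.}

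Let $o$ be whichever of the two points stays at bounded distance. Based at $o$, the metrics at time $t_1$ converge to flat $\R^n$. By Lemma \ref{persist}, the flows on $[t_1,t_2]$ converge to the static flat solution. So for a fixed radius $a=a(n)\geq2H$ there is a function $0\leq\chi\leq1$, equal to one on $B_a(o)$ and supported in $B_{2a}(o)$, with $|\Delta_{g(t)}\chi|\leq\frac1{8n}$ for $t\in[t_1,t_2]$. By \eqref{duality},
$$\Big|\chi(q)-\int\chi\,d\nu_q\Big|\leq\tfrac14.$$
If $o=q$, then $\nu_q(B_{2a}(q))\geq\frac34$, so this ball meets $B_{2H}(c(q))$. If $o=c(q)$, then $\chi(q)\geq\frac12$. In both cases $d(q,c(q))\leq3a=:C_1$.

\smallskip\noindent{\bf Step 3.} {\it The contradiction.}

Let $\Lambda=10(H+C_1)$, and let $q(\si)\in Z_\si$, $\si\in[1,3]$, be a continuous curve. Let $\si_0$ be the last parameter with $d(q(\si_0),Z_1)=3\Lambda$. By Step 1, $\si_0$ exists, $\si_0<\si_*$, and
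\begin{equation}\label{far}
d(q(\si),Z_1)\geq3\Lambda\qquad\text{for }\si\geq\si_0.
\end{equation}
The function $\si\mapsto\int d(\cdot,Z^-)\,d\nu_{q(\si)}$ is continuous, and it differs from $d(c(q(\si)),Z^-)$ by at most $H$. By Step 2 it is at most $C_1+H<\Lambda$ at $\si_0$. By Steps 1 and 2 its value at $\si=3$ tends to infinity. So it takes the value $\Lambda$ at some $\si\in(\si_0,3)$.

Write $q=q(\si)$ and $c=c(q)$. Let $p$ be a point of $Z^-$ nearest to $c$, so that
$$\Lambda-H\leq d(c,p)\leq\Lambda+H.$$
There are three cases.

{\it Case i): $p\in Z_1$.} Step 2 gives $d(q,Z_1)\leq\Lambda+H+C_1<3\Lambda$. This contradicts \eqref{far}.

{\it Case ii): $p\in Z_{\si_*}$.} The ball $B_{2H}(c)$ lies in a neck of scale one, so $\Sc\geq\frac12$ on it. Since $\Sc\geq0$ everywhere, $\int\Sc\,d\nu_q\geq\frac38$. This contradicts \eqref{facts}.

{\it Case iii): $p$ is an interior point of $Z^-$.} A shortest geodesic from $p$ to $c$ is then normal to the fixed set of $\iota$. In the neck around $p$, it therefore starts in an $x$-direction. Based at $p$, the necks subconverge to a round cylinder or to flat space, and the geodesics converge to a straight segment in the factor $\R^m$. Since $\iota$ acts on this factor by $x\mapsto-x$,
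$$d(c,\iota c)=2d(c,p)-o(1)>2H.$$
This contradicts \eqref{symm}.
\end{proof}

\begin{remark}
The constants are chosen in the following order. First come $\mu_0$ and the data $F,k_0,b$, together with $H$, $C_1$ and $\Lambda$. All of these depend only on $n$. Next comes $\de$, which determines the family $h_\si$ and then $\beta$. Last comes $r_0$. The cross-sections with $\si$ away from $[1,3]$ depend on $\de$ in an uncontrolled way, but no estimate for their evolution is used.
\end{remark}

\section{Proofs of Theorems \ref{main}, \ref{local} and \ref{cone}}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{ends} to the annulus of Theorem \ref{region}. The involution extends to $(S^n,g_L)$, so $T(g_L)\leq1$. The metrics $L^{-2}g_L$ have $\sec\geq1$, volume at least $v_0$, and lifespan at most $L^{-2}$. This proves (a).

Let $g$ be the metric on $\R^n$ from Lemma \ref{ends}, and suppose that $T(g)>1$. Then its flow satisfies $|\Riem|\leq C$ on $[0,1]$ for some $C$. The metrics $g_L$ have uniformly bounded curvature, and we may assume that $C$ is a bound for this too. Since $T(g_L)\leq1$, there are points $p_L$ and times $t_L<1$ at which the flow of $g_L$ has $|\Riem|=C+1$. But $(S^n,g_L,p_L)$ subconverges to $(\R^n,g)$ or to flat space. This contradicts Lemma \ref{persist} and proves (b).
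\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
For $n\geq5$ take $g_L$ with $L$ large. Since $T(g_L)\leq1$, Lemma \ref{persist} applied at a point of the equator gives the result.

For $n=4$ take the metric $h$ from Step 2 of the proof of Theorem \ref{cross}, with $m=2$, and let $\de\to0$. Fix a small $a>0$. By \eqref{hformula}, a fibre over $\{\de s=a\}$ is a positively curved surface, independent of $\de$, of area $4\pi(1+11a^2+O(a^4))$. Its lifespan is its area divided by $8\pi$ \cite{HaSurf}. We write this as $\frac12+2\ep$, where $\ep>0$ is small.

Based at such a fibre, $h$ converges to the product of the fibre with $\R^2$. Indeed, the form $3m\de J^\flat$ converges to a constant form, which can be absorbed into $d\theta$. By Lemma \ref{persist}, it suffices to show that $T(h)\leq\frac12+\ep$ for small $\de$.

Suppose not. Let $\tau=\frac\ep{2n}$, $t_1=\frac12-\tau$ and $t_2=t_1+2n\tau$. Let $Z$ be the fixed sphere of $\iota$. Based at $Z$, $h$ converges equivariantly to $g_S+dx^2$. By Lemma \ref{persist}, at time $t_1$ the points of $Z$ are centres of $o(1)$-necks of scale $\tau$, now without the variable $z$.

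Rescale so that $\tau=1$, use the notation of Section \ref{secpinch}, and fix $q\in Z$. The function $t\mapsto\int d(\cdot,Z)\,d\nu_{q,t;t_1}$ is continuous on $[t_1,t_2]$ and vanishes at $t_1$. By the argument of Case iii), it never takes the value $\Lambda$. So a centre of $\nu_{q,t_2;t_1}$ lies within $\Lambda+H$ of $Z$. The argument of Case ii) now gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
Let $h_\infty$ be obtained from the unit metric on $S^7$ by multiplying the lengths in the fibres of the Hopf fibration $S^3\to S^7\to S^4(\frac12)$ by $\ep=\frac1{10}$. This is a Cheeger deformation of the unit metric \cite{Che}, so the two are joined through metrics with $\sec>0$. Multiply this path by a rapidly increasing function, and apply Lemmas \ref{slow} and \ref{ends}(a). We obtain (a) with $h=\lambda^2h_\infty$, where $\lambda\leq1$ is so small that $\sec(h)>1$.

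O'Neill's formulae give $\Sc(h_\infty)=48+6\ep^{-2}-12\ep^2$. Hence
$$\Sc(g_C)=\frac{\lambda^{-2}\Sc(h_\infty)-42}{r^2}\geq\frac{600}{\lambda^2r^2}.$$
Regard the Hopf map $P$ as a map to the unit sphere in $\R^5$. Then $|dP|^2_{h_\infty}=16$.

Let $(M,g)$ be as in (b). Define $U_0:M\to\R^5$ by $U_0=\xi(r)P$, extended by zero. Here $0\leq\xi'\leq1$, $\xi=0$ up to a large radius, and $\xi'=1$ near infinity. Since $g$ is asymptotic to $g_C$ and $\Sc(g)>0$, there is a constant $C$ such that on all of $M$
\begin{equation}\label{conebounds}
|dU_0|^2\leq\frac{20}{\lambda^2},\qquad\Sc(g)\geq\frac{500}{\lambda^2|U_0|^2+C}.
\end{equation}

Fix $0<t<T(g)$. The curvature is bounded on $[0,t]$, so the heat kernel has Gaussian bounds, and \eqref{duality} and Lemma \ref{kernel}(a) apply as on a closed manifold. Let $U$ be the solution of the heat equation along the flow given by $U(q,t)=\int U_0\,d\nu_{q,t;0}$. Since $U_0$ is Lipschitz, $U-U_0$ and $dU$ are bounded. We have $(\partial_t-\Delta)|dU|^2=-2|\nabla^2U|^2$, so the maximum principle gives $|dU|^2\leq20/\lambda^2$.

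On a large cross-section, $U(\cdot,t)/|U(\cdot,t)|$ is homotopic to the Hopf map, which is not null-homotopic. As $M$ is contractible, there must be a point $q$ with $U(q,t)=0$. Since $(\partial_t-\Delta)|U|^2=-2|dU|^2$, \eqref{duality} gives
$$\lambda^2\int|U_0|^2\,d\nu_{q,t;0}\leq40t.$$
Lemma \ref{kernel}(a), \eqref{conebounds} and Jensen's inequality now imply
$$\frac4t\geq\int\Sc(g)\,d\nu_{q,t;0}\geq\frac{500}{40t+C}.$$
Hence $t\leq C/85$, and so $T(g)<\infty$.
\end{proof}

\end{document}
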